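\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Leb}{{\rm Leb}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Renewal measures and Getoor's conjecture for L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Getoor conjectured that L\'evy processes, apart from those that behave like uniform motion, satisfy Hunt's hypothesis that semipolar sets are polar. We disprove the conjecture. There are counterexamples with smooth transition densities, both among subordinators with zero drift and among processes of unbounded variation. Moreover, Hunt's hypothesis is not preserved by independent sums.

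On the other hand, we prove the conjecture on the line under an aperiodicity condition. This covers all processes with unimodal L\'evy measure, and in particular all self-decomposable ones. The approach is Fourier analysis of the renewal measure at small scales.
\end{abstract}

\section{Introduction}

A substantial part of the potential theory of Markov processes rests on Hunt's hypothesis~\cite{Hunt}:
\begin{itemize}
\item[\textbf{(H)}] Every semipolar set is polar.
\end{itemize}
Under the usual duality assumptions, (H) is equivalent to the bounded maximum principle and to several other classical principles~\cite{BG,HS21}.

Our setting is a real L\'evy process $X$ with L\'evy measure $\Pi$ and exponent $\psi$, so $\E e^{i\xi X_t}=e^{-t\psi(\xi)}$. (Definitions are recalled in Section~\ref{sec:results}.) Hypothesis (H) fails for uniform motion. More generally, it fails for processes of bounded variation with nonzero drift, since a point is then thin but not polar. Getoor conjectured some fifty years ago that, apart from such translation-like exceptions, L\'evy processes satisfy (H); see~\cite{GR,Rao,HS21}. The basic test case is that of subordinators with zero drift, for which points are polar by Kesten's theorem~\cite{Kesten}.

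Earlier work has been in the positive direction. Kanda~\cite{Kanda76} and Forst~\cite{Forst} proved (H) for processes with densities satisfying $|\Im\psi|\le C(1+\Re\psi)$. Rao~\cite{Rao} relaxed this to
\[
|1+\psi|\le(1+\Re\psi)\,f(1+\Re\psi),\qquad\text{where $f$ increases and }\int^\infty\frac{d\lambda}{\lambda f(\lambda)}=\infty .
\]
Further classes were found by Glover \& Rao~\cite{GR} and by Hu, Sun \& Zhang~\cite{HS12,HSZ,HS18}. The survey~\cite{HS21} leaves open the case of subordinators with zero drift, as well as the question whether (H) passes to sums of independent processes. We know of no later resolution of either problem.

In this paper, we answer both questions negatively (Theorems~\ref{thm:main} and~\ref{thm:sum}). We also identify the source of the failure: the conjecture is true on the line when $\Re\psi$ has no deep dips (Theorem~\ref{thm:aper}).

The method has a parallel in renewal theory with infinite mean. Melbourne \& Terhesiu~\cite{MT}, building on Erickson~\cite{Erickson} and Feller \& Orey~\cite{FO}, symmetrise the renewal measure, so that only the real part of its transform $\hat T$ appears. They test this real part with Fej\'er kernels, and away from frequency zero they assume nothing beyond aperiodicity. Passing to the real part is decisive for tail exponent one, where $\Re\hat T$ is integrable while $\hat T$ need not be. A drift produces the same borderline at high frequencies. For L\'evy processes, the corresponding integrals are the classical energies of Kanda~\cite{Kanda76} and Hawkes~\cite{Hawkes}, and the criteria in Section~\ref{sec:pre} are essentially known. The new idea is to let aperiodicity degenerate along a sequence of scales, in such a way that the resonances of $\Re\hat T$ fall on zeros of the Fej\'er kernel.

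Two families of examples illustrate the dichotomy.

\begin{example}[Subordinators between two stable laws]\label{ex:stable}
Let $0<\alpha<\beta<1$. Consider subordinators with zero drift whose L\'evy density satisfies
\begin{equation}\label{eq:type}
y^{-1-\alpha}\le\frac{d\Pi}{dy}\le Cy^{-1-\beta}\quad\text{for $0<y\le1$.}
\end{equation}
They have bounded $C^\infty$ transition densities. Whether they all satisfy (H) was left open in~\cite{HSZ}. For every pair $\alpha<\beta$, we give an explicit one that does not. When $\alpha=\beta$, hypothesis (H) holds by the Kanda--Forst theorem.
\end{example}

\begin{example}[Unimodal L\'evy measures]\label{ex:unimodal}
Suppose that $\Pi$ has a density that is nondecreasing on $(-\infty,0)$ and nonincreasing on $(0,\infty)$. This includes all self-decomposable processes. No symmetry or scaling is assumed. Then (H) fails if and only if $X$ has bounded variation and nonzero drift.
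\end{example}

Section~\ref{sec:results} contains the statements. In Section~\ref{sec:steps}, we reduce Theorem~\ref{thm:main} to three propositions, which are proved in Sections~\ref{sec:pre} and~\ref{sec:complete}. The other theorems are proved in Sections~\ref{sec:aper} and~\ref{sec:sum}, and the two examples are verified in Section~\ref{sec:ex}.

\paragraph{Notation}
For nonnegative quantities, $a\ll b$ and $a=O(b)$ both mean $a\le Cb$ with $C$ constant. Lebesgue measure of $A\subset\R$ is denoted $|A|$, and $A-B=\{a-b:a\in A,\,b\in B\}$. We set $\hat\mu(\xi)=\int e^{i\xi y}\,d\mu(y)$.

\section{Hunt's hypothesis for L\'evy processes on the line}
\label{sec:results}

Let $X$ be a real L\'evy process with $X_0=0$, Gaussian coefficient $\sigma^2$ and L\'evy measure $\Pi$. It has \emph{bounded variation} if $\sigma=0$ and $\int\min\{1,|y|\}\,d\Pi<\infty$. In that case
\begin{equation}\label{eq:BV}
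\psi(\xi)=-iv\xi+\chi(\xi),\qquad\chi(\xi)=\int(1-e^{i\xi y})\,d\Pi(y),
\end{equation}
and $v$ is called the \emph{drift}.

Write $\P_x$ for the law of $x+X$. For a Borel set $A$, let $\tau_A=\inf\{t>0:X_t\in A\}$. The probability $\P_x(\tau_A=0)$ is $0$ or $1$, and $x$ is \emph{regular} for $A$ in the second case. The set $A$ is \emph{thin} if it has no regular points, and \emph{semipolar} if it is covered by countably many thin sets. It is \emph{polar} if $\P_x(\tau_A<\infty)=0$ for all $x$, and \emph{essentially polar} if this holds for almost all $x$.

For $\lambda>0$, define the discounted renewal measure and its transform
\[
U_\lambda(I)=\int_0^\infty e^{-\lambda t}\,\P(X_t\in I)\,dt,\qquad\hat T_\lambda=\hat U_\lambda=(\lambda+\psi)^{-1}.
\]
We say that $X$ has \emph{resolvent densities} if the measures $U_\lambda$ are absolutely continuous. Polar and essentially polar sets then coincide~\cite{Hawkes}.

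Our main result is the following.

\begin{thm}[Failure of Getoor's conjecture]\label{thm:main}
Let $Y$ be any real L\'evy process of bounded variation with zero drift. There is an independent subordinator $Z$ with zero drift such that $X=Y+Z$ has a compact thin set that is not essentially polar. The L\'evy measure of $Z$ is infinite and has a $C^\infty$ density on $\R\setminus\{0\}$.

The same statement holds with $Z$ a process of unbounded variation in place of a subordinator.
\end{thm}

\begin{rmk}
(a) An infinite absolutely continuous L\'evy measure yields transition densities~\cite[Theorem~27.7]{Sato}, so $X$ has them. If $Y$ is stable with index $\alpha<1$, then $\Re\psi\gg|\xi|^\alpha$ and the densities are bounded and $C^\infty$.

(b) If $K$ is the set in the theorem and $X'$ is any independent L\'evy process in $\R^{d-1}$, then $K\times\R^{d-1}$ is thin and not essentially polar for $(X,X')$. Hence there are counterexamples with smooth densities in every dimension.
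\end{rmk}

\begin{thm}\label{thm:sum}
There exist two independent subordinators with zero drift and $C^\infty$ transition densities, each satisfying (H), whose sum does not satisfy (H).
\end{thm}

For the positive results, recall that $\Re\psi$ vanishes at a nonzero frequency exactly when $X_1$ is carried by a translate of a lattice. We use a uniform version of aperiodicity:
\begin{itemize}
\item[\textbf{(A)}] There exists $c>0$ such that $\Re\psi(\xi)\ge c\sup_{|\eta|\le|\xi|}\Re\psi(\eta)$ for all large $|\xi|$.
\end{itemize}
No condition is placed on $\Im\psi$.

\begin{thm}[Getoor's conjecture under aperiodicity]\label{thm:aper}
Suppose that $X$ has resolvent densities and satisfies (A). Then (H) fails if and only if $X$ has bounded variation and nonzero drift.
\end{thm}

Without (A), there is an exact test for lower bounds on $\Re\psi$. Cases of part~(a) with $g(r)$ close to $r/\log r$ are due to Hu \& Sun~\cite{HS18}.

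\begin{thm}\label{thm:test}
Let $g:[1,\infty)\to[0,\infty)$ be continuous and nondecreasing. Consider processes with resolvent densities such that $\Re\psi(\xi)\ge g(|\xi|)$ for $|\xi|\ge1$.
\begin{itemize}
\item[(a)] If $\int_1^\infty g(r)r^{-2}\,dr=\infty$, then they all satisfy (H).
\item[(b)] Otherwise, they include a subordinator with zero drift that violates (H).
\end{itemize}
\end{thm}

We do not obtain a characterisation of (H) that is valid for all exponents, and the positive results are restricted to dimension one.

\section{Main results used in the proof of Theorem~\ref{thm:main}}
\label{sec:steps}

For a probability measure $\mu$ and a compact set $K\subset\R$, define
\[
\cE_\lambda(\psi,\mu)=\frac1{2\pi}\int_\R|\hat\mu|^2\,\Re\hat T_\lambda\,d\xi,
\qquad
S_K(t)=\E\big|K-\overline{X[0,t]}\big|,
\]
where $X[0,t]=\{X_s:0\le s\le t\}$. Note that $S_K(t)<\infty$, since the number of successive displacements of size at least $1$ before time $t$ has finite mean.

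The first two results express the failure of (H) in terms of these quantities. They go back to Kanda~\cite{Kanda76,Kanda78} and Hawkes~\cite{Hawkes}.

\begin{prop}\label{prop:lower}
If $\mu$ is carried by $K$, then $S_K(t)\ge t/(2e\,\cE_{1/t}(\psi,\mu))$ for all $t>0$.
\end{prop}

\begin{prop}\label{prop:thin}
Suppose that $S_K(1)>0$ and $S_K(2^{-n})\ll2^{-n}$ for $n\ge0$. Then $K$ contains a compact thin set that is not essentially polar.
\end{prop}

If $X$ has bounded variation and drift $v$, then almost surely
\begin{equation}\label{eq:range}
\big|\overline{X[0,t]}\big|\le|v|t .
\end{equation}
Indeed, cutting at finitely many large jumps covers the range by finitely many closed intervals, with total length at most $|v|t$ plus the sum of the moduli of the remaining jumps.

The third result is the heart of the matter. At an arbitrarily small cost in energy, the drift can be divided by $m$ provided that each point is replaced by exactly $m$ points. Let $\omega_{m,x}$ be the uniform probability measure on $\{0,x,\dots,(m-1)x\}$.

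\begin{prop}\label{prop:step}
Let $\psi$ be as in~\eqref{eq:BV} with $v>0$, and let $\mu$ be a probability measure. Then $\cE_1(\psi,\mu)<\infty$.

Moreover, let $\rho\ge0$ and $\delta>0$. For every sufficiently large integer $m$, and then every sufficiently small $x>0$, there is a probability measure $\pi$ on $[x/2,2x]$ with mean $x$ and $C^\infty$ density, such that
\[
\cE_1(\psi',\mu*\omega_{m,x})\le\cE_1(\psi,\mu)+\delta .
\]
Here, writing $\check\pi$ for the reflection of $\pi$,
\[
\psi'(\xi)=-i\frac vm\xi+\chi(\xi)+\int(1-e^{i\xi y})\,d\Pi'(y),
\qquad
\Pi'=\frac1x\Big\{\Big(v-\frac vm+\rho\Big)\pi+\rho\check\pi\Big\}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\rho=0$ for the first assertion and $\rho=1$ for the second.

\vspace{1ex}\noindent\textbf{Step 1: Construction.}
Start with the process $X^{(0)}_t=Y_t+t$, with exponent $\psi_0$. Set $v_0=\eps_0=1$, $\mu_0=\delta_0$ and $K_0=\{0\}$.

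Given the data at level $n-1$, apply Proposition~\ref{prop:step} to $(\psi_{n-1},\mu_{n-1})$ with $\delta=2^{-n}$. This produces $m_n\ge2$, $x_n$, a measure $\Pi_n=\Pi'$ and an exponent $\psi_n=\psi'$. We take $x_n$ so small that
\begin{equation}\label{eq:small}
m_nx_n\le\tfrac12\eps_{n-1},\qquad\int y^2\,d\Pi_n\le2^{-n}\eps_{n-1}^2,\qquad\Pi_n(\R)\ge1 .
\end{equation}
Set $v_n=v_{n-1}/m_n$ and $\mu_n=\mu_{n-1}*\omega_{m_n,x_n}$, and let $K_n$ be the support of $\mu_n$. Then $\#K_n\le m_1\cdots m_n=1/v_n$.

Let $J^{(n)}$ be a compound Poisson process with L\'evy measure $\Pi_n$, independent of everything so far. It has mean $(v_{n-1}-v_n)t$. The process with exponent $\psi_n$ is
\[
X^{(n)}_t=Y_t+J^{(1)}_t+\dots+J^{(n)}_t+v_nt .
\]
By~\eqref{eq:range}, the compact set $K_n-\overline{X^{(n)}[0,t]}$ has measure at most $t$. Hence we can choose $\eps_n\in(0,\frac12\eps_{n-1}]$ such that, with probability at least $1-2^{-n}$,
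\begin{equation}\label{eq:fat}
\big|K_n-\overline{X^{(n)}[0,t]}+[-2\eps_n,2\eps_n]\big|\le t+2^{-n}\quad\text{for $t=1,\tfrac12,\dots,2^{-n}$.}
\end{equation}
This completes level $n$.

By~\eqref{eq:small}, the series of martingales in
\[
Z_t=t+\sum_{k\ge1}\big(J^{(k)}_t-(v_{k-1}-v_k)t\big)
\]
converges in $L^2$. The limit is a L\'evy process with L\'evy measure $\sum_k\Pi_k$. This measure is infinite, and it has a smooth density on $\R\setminus\{0\}$ since $x_k\to0$. If $\rho=0$, then $Z=\sum_kJ^{(k)}$ is a subordinator with zero drift. If $\rho=1$, then $\int|y|\,d\Pi_k\ge2$ for all $k$, so $Z$ has unbounded variation.

Let $X=Y+Z$, with exponent $\psi$. Define the compact set
\[
K=\Big\{\sum_{k\ge1}j_kx_k:\ j_k\in\{0,\dots,m_k-1\}\Big\}.
\]
The measures $\mu_n$ converge weakly to a probability measure $\mu$ on $K$.

\vspace{1ex}\noindent\textbf{Step 2: Lower bound.}
We have $\psi_n\to\psi$ and $\hat\mu_n\to\hat\mu$ pointwise. By Fatou's lemma,
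\[
\cE_1(\psi,\mu)\le\liminf_{n\to\infty}\cE_1(\psi_n,\mu_n)\le\cE_1(\psi_0,\mu_0)+1<\infty .
\]
Hence $S_K(1)>0$ by Proposition~\ref{prop:lower}.

\vspace{1ex}\noindent\textbf{Step 3: Upper bound.}
By~\eqref{eq:small}, $K\subset K_n+[0,\eps_n]$. Also, $X-X^{(n)}$ is a martingale with variance at most $2^{-n}\eps_n^2$ at time $1$. By the maximal inequality, $\sup_{t\le1}|X_t-X^{(n)}_t|\le\eps_n$ with probability at least $1-2^{-n}$.

Fix $t=2^{-j}$. By~\eqref{eq:fat}, for all $n\ge j$ we have $|K-\overline{X[0,t]}|\le t+2^{-n}$ with probability at least $1-2^{1-n}$. Letting $n\to\infty$ gives $S_K(t)\le t$. The theorem now follows from Proposition~\ref{prop:thin}.
\end{proof}

\section{Prerequisites from potential theory}
\label{sec:pre}

We begin with the inversion formula, which is the analogue of~\cite[Proposition~4.1]{MT}. Let $f$ be real, continuous and compactly supported, and set $G(z)=\int f(x)f(x+z)\,dx$. Since $G$ is even, its integral against $U_\lambda$ is unchanged when $U_\lambda$ is symmetrised. The symmetrised measure has transform $\Re\hat T_\lambda$, while $\hat G=|\hat f|^2$ is integrable. By Fubini's theorem,
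\begin{equation}\label{eq:inv}
\int G\,dU_\lambda=\frac1{2\pi}\int|\hat f|^2\,\Re\hat T_\lambda\,d\xi .
\end{equation}

We apply this to $f=\mu*k_\eps$, where $k_\eps$ is a continuous probability density supported in $[-\eps,\eps]$. The right-hand side is then at most $\cE_\lambda(\psi,\mu)$, and by Fatou's lemma it converges to this value as $\eps\to0$. Since $G\ge0$, it follows that $\cE_\lambda(\psi,\mu)$ is nonincreasing in $\lambda$.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $f=\mu*k_\eps$ and $L(x)=\int_0^tf(x+X_s)\,ds$. Then $\E\int L\,dx=t$, and by~\eqref{eq:inv},
\[
\E\int L^2\,dx=2\int_0^t(t-s)\,\E G(X_s)\,ds\le2et\int G\,dU_{1/t}\le2et\,\cE_{1/t}(\psi,\mu).
\]
The function $L$ vanishes outside $K+[-\eps,\eps]-\overline{X[0,t]}$. By the Cauchy--Schwarz inequality,
\[
t^2\le S_{K+[-\eps,\eps]}(t)\cdot2et\,\cE_{1/t}(\psi,\mu).
\]
Now let $\eps\to0$ and use dominated convergence.
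\end{proof}

Let $\P_\Leb=\int\P_x\,dx$. This measure is invariant under time shifts. Let $N_t$ be the number of $s\in(0,t]$ with $X_s\in K$. The set $\overline{X[0,t]}\setminus X(0,t]$ is countable, so
\begin{equation}\label{eq:hit}
S_K(t)=\P_\Leb(N_t>0)=\P_\Leb(\tau_K\le t)\quad\text{whenever $|K|=0$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
We have $|K|\le S_K(2^{-n})\to0$, so~\eqref{eq:hit} applies. Partition $(0,2]$ into intervals of length $2^{-n}$. The number of these intervals containing a visit to $K$ increases to $N_2$ as $n\to\infty$. Hence
\[
\E_\Leb N_2\le\sup_n2^{n+1}S_K(2^{-n})<\infty .
\]
Consider the measure $\P_\Leb(\tau_K\le1,\ X_{\tau_K}\in\cdot\,)$ on $K$. Its total mass is $S_K(1)\in(0,\infty)$. It does not charge the points regular for $K$, since by the strong Markov property a visit to such a point by time $1$ forces $N_2=\infty$. Therefore it charges a compact set $K'\subset K$ containing no point regular for $K$.

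In particular, $K'$ is not essentially polar. Points of $K'$ are not regular for $K'$ because $\tau_{K'}\ge\tau_K$. Points outside $K'$ are not regular for $K'$ because $K'$ is closed. So $K'$ is thin.
\end{proof}

For the positive results we need a converse, due to Kanda~\cite{Kanda78} and Rao~\cite{Rao}. We deduce it from two standard facts. First, a nonpolar Borel set contains a nonpolar compact set~\cite[Section~I.10]{BG}. Second, if $X$ has resolvent densities, then a nonpolar compact set carries a probability measure $\mu$ with $\cE_1(\psi,\mu)<\infty$; see~\cite{Hawkes} or~\cite[Chapter~II]{Bertoin}.

\begin{prop}\label{prop:Rao}
Suppose that $X$ has resolvent densities and that (H) fails. Then there is a probability measure $\mu$ with $\cE_1(\psi,\mu)<\infty$ such that the limit
\[
\kappa=\lim_{\lambda\to\infty}\lambda\int\frac{|\hat\mu|^2}{|\lambda+\psi|^2}\,d\xi
\]
exists and lies in $(0,\infty)$.
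\end{prop}

\begin{proof}
There is a thin nonpolar set $A$. It is the union over $j\ge1$ of the sets $\{x\in A:\E_xe^{-\tau_A}\le1-1/j\}$. One of these is nonpolar, and so contains a nonpolar compact set $K$. Choose $\mu$ on $K$ with $\cE_1(\psi,\mu)<\infty$.

We have $\E_xe^{-\tau_K}\le1-1/j$ on $K$. The strong Markov property at successive visits gives $\E_xN_1\le ej\,\P_x(\tau_K\le1)$ for all $x$. Hence $M=\E_\Leb N_1<\infty$. By invariance,
\[
|K|\le\P_\Leb(N_{1/n}>0)\le\E_\Leb N_{1/n}=M/n .
\]
So $|K|=0$, and $S_K(1/n)\le M/n$ by~\eqref{eq:hit}. Proposition~\ref{prop:lower} now gives $\cE_n(\psi,\mu)\ge(2eM)^{-1}$. By monotonicity, $\cE_\lambda(\psi,\mu)$ has a finite positive limit as $\lambda\to\infty$.

Finally, $\Re\hat T_\lambda=(\lambda+\Re\psi)|\lambda+\psi|^{-2}$. Since $|\lambda+\psi|\ge|1+\psi|$ for $\lambda\ge1$, the contribution of the term $\Re\psi$ tends to zero by dominated convergence.
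\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:main}}
\label{sec:complete}

It remains to prove Proposition~\ref{prop:step}. Fix $v>0$ and $\rho\ge0$. For $m\ge2$, define
\[
\phi_m(\theta)=-i\frac vm\theta+\Big(v-\frac vm+\rho\Big)(1-e^{i\theta})+\rho(1-e^{-i\theta}).
\]
Then
\begin{equation}\label{eq:phi}
\Re\phi_m=a(1-\cos\theta),\qquad\Im\phi_m=-\frac vm\big(\theta+(m-1)\sin\theta\big),
\end{equation}
where $a=v-\frac vm+2\rho\in[\frac v2,v+2\rho]$. Also define the normalised Fej\'er kernel
\[
F_m(\theta)=|\hat\omega_{m,1}(\theta)|^2=\frac{1-\cos m\theta}{m^2(1-\cos\theta)}\le1 .
\]

\subsection{Cancellation of the resonances}

For integers $l\neq0$ of moderate size, $\Re(1/\phi_m)$ has a sharp peak near $\theta=2\pi l-2\pi l/m$. This point is a zero of $F_m$, which explains the next estimate.

\begin{lemma}\label{lem:Fejer}
$\int_\R F_m\,\Re(1/\phi_m)\,d\theta\ll m^{-1/2}$, with a constant depending only on $v$ and $\rho$.
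\end{lemma}

\begin{proof}
Write $\theta=2\pi l+\eta$ with $l\in\Z$ and $|\eta|\le\pi$, and set $s=2\pi l+m\eta$. Then $\cos m\theta=\cos s$, so
\[
F_m\,\Re(1/\phi_m)=\frac{a(1-\cos s)}{m^2|\phi_m|^2}.
\]
By~\eqref{eq:phi}, $m\Re\phi_m\gg m\eta^2$, and
\[
m\Im\phi_m=-v\{s+(m-1)(\sin\eta-\eta)\}=-vs+O(m\eta^2).
\]
Hence $m|\phi_m|\gg|s|+m\eta^2$. It follows that
\[
F_m\,\Re(1/\phi_m)\ll\frac{\min\{1,s^2\}}{(|s|+m\eta^2)^2}\ll\frac1{(1+|s|+m\eta^2)^2}.
\]
For fixed $\eta$, the values of $s$ form a progression with difference $2\pi$. The sum over $l$ is therefore $O((1+m\eta^2)^{-1})$. Integrating over $\eta$ gives the result.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}

By dominated convergence and Tonelli's theorem respectively,
\begin{equation}\label{eq:chi}
\lim_{|\xi|\to\infty}\frac{\chi(\xi)}{\xi}=0,\qquad\int\frac{\Re\chi(\xi)}{1+\xi^2}\,d\xi=\pi\int(1-e^{-|y|})\,d\Pi(y)<\infty .
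\end{equation}
Hence $|1+\psi|\gg1+|\xi|$ and $\cE_1(\psi,\mu)<\infty$.

We first treat jumps of exact size $\pm x$. The corresponding exponent is
\[
\psi_x(\xi)=\chi(\xi)+x^{-1}\phi_m(x\xi).
\]
Fix $m$. By~\eqref{eq:phi}, $\phi_m$ vanishes only at $\theta=0$. Moreover, $\phi_m(\theta)/\theta$ tends to $-iv$ as $\theta\to0$ and to $-iv/m$ as $|\theta|\to\infty$. So there exists $c_m>0$ with $|\phi_m(\theta)|\ge c_m|\theta|$ for all $\theta$. Using~\eqref{eq:chi} for large $|\xi|$, and $|1+\psi_x|\ge1$ otherwise, we find $c>0$ independent of $x$ such that
\begin{equation}\label{eq:dom}
|1+\psi_x(\xi)|\ge c(1+|\xi|)\quad\text{for all $\xi\in\R$, $x>0$.}
\end{equation}

Now $2\pi\cE_1(\psi_x,\mu*\omega_{m,x})\le I_1(x)+I_2(x)$, where
\[
I_1(x)=\int\frac{1+\Re\chi(\xi)}{|1+\psi_x(\xi)|^2}\,|\hat\mu(\xi)|^2\,d\xi,
\qquad
I_2(x)=\int\frac{x^{-1}\Re\phi_m(x\xi)}{|1+\psi_x(\xi)|^2}\,F_m(x\xi)\,d\xi .
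\]
As $x\to0$, we have $\psi_x\to\psi$ pointwise. By~\eqref{eq:chi},~\eqref{eq:dom} and dominated convergence, $I_1(x)\to2\pi\cE_1(\psi,\mu)$.

In $I_2$, substitute $\theta=x\xi$ to obtain
\[
I_2(x)=\int\frac{\Re\phi_m(\theta)\,F_m(\theta)}{|x+x\chi(\theta/x)+\phi_m(\theta)|^2}\,d\theta .
\]
By~\eqref{eq:dom}, the integrand is at most $a(1-\cos\theta)(c\theta)^{-2}$, which is integrable. By~\eqref{eq:chi}, $x\chi(\theta/x)\to0$. Hence $I_2(x)\to\int F_m\Re(1/\phi_m)\,d\theta$.

By Lemma~\ref{lem:Fejer}, for every large $m$ and then every small $x$,
\[
\cE_1(\psi_x,\mu*\omega_{m,x})\le\cE_1(\psi,\mu)+\delta/2 .
\]

Finally, fix such $m$ and $x$, and let $\pi$ converge weakly to $\delta_x$ through measures of the stated form. Then $\psi'\to\psi_x$ pointwise. The total mass of $\Pi'$ does not depend on $\pi$, so $|1+\psi'|\gg1+|\xi|$ and $\Re\psi'\ll1+\Re\chi$ uniformly in $\pi$. By~\eqref{eq:chi} and dominated convergence, $\cE_1(\psi',\mu*\omega_{m,x})\to\cE_1(\psi_x,\mu*\omega_{m,x})$. This completes the proof. \qed

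\section{Proof of Theorems~\ref{thm:aper} and~\ref{thm:test}}
\label{sec:aper}

\subsection{Tail estimates}

In this subsection, $X$ has resolvent densities and (H) fails. Take $\mu$ and $\kappa$ from Proposition~\ref{prop:Rao}, and set
\[
\Phi(\lambda)=\int\frac{|\hat\mu|^2}{|\lambda+\psi|^2}\,d\xi,\qquad d\nu=\frac{|\hat\mu|^2}{|1+\psi|^2}\,d\xi .
\]
Then $\lambda\Phi(\lambda)\to\kappa$ and $\int(1+\Re\psi)\,d\nu<\infty$. Part~(b) below is close in spirit to the argument in~\cite{Rao}.

\begin{lemma}\label{lem:tail}
For all large $r$,
\[
\text{(a)}\quad\nu(|\xi|>r)\gg r^{-1},\qquad\qquad\text{(b)}\quad\nu(|\psi|>r)\gg r^{-1}.
\]
\end{lemma}

\begin{proof}
For $\lambda\ge1$, the contribution of a set $D$ to $\lambda\Phi(\lambda)$ is at most $\lambda\nu(D)$. So it suffices to find $\lambda$ proportional to $r$ for which the complementary set contributes at most $\kappa/2+o(1)$.

For (a), take $\lambda=4r/\kappa$. The set $\{|\xi|\le r\}$ contributes at most $2r/\lambda=\kappa/2$.

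For (b), take $\lambda=8r$. On $\{|\psi|\le r\}$, we have $|\lambda+\psi|\ge8r\ge4|r+\psi|$. This set therefore contributes at most $\frac12r\Phi(r)\to\kappa/2$.
\end{proof}

Let $g\ge0$ be continuous and nondecreasing, with $g(|\xi|)\ll1+\Re\psi(\xi)$ for $|\xi|\ge1$. By Tonelli's theorem,
\begin{equation}\label{eq:Stieltjes}
\int_1^\infty\nu(|\xi|>r)\,dg(r)\le\int_{|\xi|>1}g(|\xi|)\,d\nu<\infty .
\end{equation}
Combining this with Lemma~\ref{lem:tail}(a),
\begin{equation}\label{eq:g}
\int_1^\infty g(r)r^{-2}\,dr=g(1)+\int_1^\infty r^{-1}\,dg(r)<\infty .
\end{equation}

\subsection{The proofs}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Part (a) is the contrapositive of~\eqref{eq:g}.

For (b), let $Y$ be the subordinator with zero drift and L\'evy density $Cg(2/y)/y$ on $(0,2]$. It exists because $\int_0^2g(2/y)\,dy=2\int_1^\infty g(r)r^{-2}\,dr<\infty$. For $|\xi|\ge1$, the jumps in $[1/|\xi|,2/|\xi|]$ contribute at least $C(1-\cos1)(\log2)\,g(|\xi|)$ to the real part of its exponent. Take $C$ large and apply Theorem~\ref{thm:main}.
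\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aper}]
The ``if'' direction is classical. It also follows by taking $K=\{0\}$ in Propositions~\ref{prop:lower} and~\ref{prop:thin}, and using~\eqref{eq:range} and~\eqref{eq:chi}.

Conversely, suppose that (H) fails. Define
\[
Q(r)=\sigma^2r^2+\int\min\{1,r^2y^2\}\,d\Pi(y).
\]
Since $1-u^{-1}\sin u\gg\min\{1,u^2\}$, the average of $\Re\psi$ over $[0,r]$ is $\gg Q(r)$. By (A), $\Re\psi(\xi)\gg Q(|\xi|)$ for large $|\xi|$. So~\eqref{eq:Stieltjes} and~\eqref{eq:g} hold with $g=Q$. Now~\eqref{eq:g} says that $\sigma=0$ and $\int\min\{1,|y|\}\,d\Pi<\infty$. Thus $X$ has bounded variation.

Suppose for contradiction that the drift is zero. Since $U_1$ has no atom, $\Pi$ is infinite. We have $|\psi(\xi)|\le B(|\xi|)$, where
\[
B(r)=\int\min\{2,r|y|\}\,d\Pi(y)
\]
increases to infinity. By Lemma~\ref{lem:tail}(b), $\nu(|\xi|>r)\ge\nu(|\psi|>B(r))\gg1/B(r)$ for large $r$. Hence by~\eqref{eq:Stieltjes},
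\begin{equation}\label{eq:QB}
\int_1^\infty\frac{dQ(r)}{B(r)}<\infty .
\end{equation}
For $1\le r_1<r$, we have $(Q(r)-Q(r_1))/B(r)\le\int_{r_1}^\infty dQ/B$. It follows that $Q(r)/B(r)\to0$.

Next, set
\[
W(r)=\int_r^\infty\frac{dQ(s)}{s}=2\int|y|\,(1-r|y|)^+\,d\Pi(y).
\]
This function is continuous and positive, and it decreases to zero. Comparing integrands, $B(r)\le\frac12rW(r)+2Q(r)$. Since $Q=o(B)$, we obtain $B(r)\le rW(r)$ for all $r$ beyond some $r_2$. Therefore
\[
\int_{r_2}^\infty\frac{dQ(r)}{B(r)}\ge\int_{r_2}^\infty\frac{dQ(r)}{rW(r)}=-\int_{r_2}^\infty\frac{dW}{W}=\infty,
\]
contradicting~\eqref{eq:QB}.
\end{proof}

\section{Proof of Theorem~\ref{thm:sum}}
\label{sec:sum}

Let $Y'$ and $Y''$ be independent stable subordinators with exponent $(-i\xi)^{1/2}$. Carry out the construction in Section~\ref{sec:steps} with $Y=Y'+Y''$ and $\rho=0$. Let $M_k$ be the total mass of $\Pi_1+\dots+\Pi_k$. Since $m_{k+1}$ is chosen after $\Pi_k$ and may be arbitrarily large, we can arrange that $v_{k+1}\le M_k^{-2}$ for all $k\ge1$. Define
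\[
X'=Y'+\sum_{k\text{ even}}J^{(k)},\qquad X''=Y''+\sum_{k\text{ odd}}J^{(k)} .
\]
These are independent subordinators with zero drift and $C^\infty$ transition densities, and their sum violates (H). We show that $X'$ satisfies (H). The argument for $X''$ is the same with $k$ odd.

Let $\psi$ denote the exponent of $X'$. Let $k$ be even and set $\lambda=1/v_{k+1}\ge M_k^2$. Level $k+1$ is absent from $X'$, and the levels beyond it have total mean at most $v_{k+1}$ at time $1$. Hence
\[
\Re\psi\gg|\xi|^{1/2},\qquad|\psi|\le|\xi|^{1/2}+2M_k+|\xi|/\lambda .
\]
We claim that, uniformly in $k$ and $\xi$,
\begin{equation}\label{eq:claim}
\frac{\lambda}{|\lambda+\psi|^2}\ll\frac{1+\Re\psi}{|1+\psi|^2}.
\end{equation}
If $|\xi|\le\lambda^2$, then $|1+\psi|^2\ll\lambda+|\xi|\ll\lambda(1+\Re\psi)$, while the left-hand side is at most $1/\lambda$. If $|\xi|>\lambda^2$, then $\lambda\ll\Re\psi$ and $|\lambda+\psi|\ge|1+\psi|$. This proves the claim.

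Let $\mu$ be a probability measure with $\cE_1(\psi,\mu)<\infty$. By~\eqref{eq:claim} and dominated convergence, $\lambda\int|\hat\mu|^2|\lambda+\psi|^{-2}\,d\xi\to0$ along the sequence $\lambda=1/v_{k+1}$. So (H) holds by Proposition~\ref{prop:Rao}. \qed

\section{Examples}
\label{sec:ex}

\subsection{Subordinators between two stable laws}

We return to Example~\ref{ex:stable}. The mechanism is that of Section~\ref{sec:steps}, but we need explicit scales, and we allow the jump size to be a multiple of the spacing of the progression. For this purpose it is simpler to follow the paths directly.

Choose integers $1\le A<B$ with $\alpha<A/B<\beta$. For $k\ge0$, set
\[
T_k=2^{-Ak^2},\qquad d_k=2^{-Bk^2},\qquad v_k=d_k/T_k .
\]
For $k\ge1$, set
\[
m_k=\frac{v_{k-1}}{v_k},\qquad w_k=m_kd_k=v_{k-1}T_k,\qquad x_k=2^{-k}w_k,\qquad c_k=\frac{v_{k-1}-v_k}{x_k}.
\]
Note that $m_k\ge2^k$ is a power of $2$, so $x_k$ is a positive integer multiple of $d_k$. Also,
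\begin{equation}\label{eq:scales}
x_{k+1}\le w_{k+1}\le2^{-k}d_k,\qquad c_k\le2^k/T_k,\qquad T_k\sum_{j<k}c_j\le2^{1-k}.
\end{equation}

Let $Y$ be the stable subordinator with L\'evy density $y^{-1-\alpha}$. Define $X$ by adding to $Y$, independently for each $k\ge1$, \emph{jumps of level $k$} at rate $c_k$. Such a jump has size $x_k+u$, where $u$ is uniform on $[0,d_{k+2}]$. We call $x_k$ its nominal size and $u$ its excess. Since $\sum_kc_kx_k=1$, the process $X$ is a subordinator with zero drift.

Level $k$ contributes the density $c_k/d_{k+2}\le2^{(A+B)k^2+O(k)}$ on an interval contained in $[x_k,2x_k]$. These intervals are disjoint, and $x_k=2^{-Bk^2+O(k)}$. Since $A<\beta B$, condition~\eqref{eq:type} holds.

Let $\eps_k=2^{-k/4}$. For a large integer $k_0$, define the compact set
\[
K=\Big\{\sum_{k>k_0}j_kd_k:\ j_k\in\Z,\ 0\le j_k\le(1+6\eps_k)m_k\Big\}.
\]
By Proposition~\ref{prop:thin}, the next two lemmas show that (H) fails.

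\begin{lemma}
If $k_0$ is large enough, then $S_K(1)>0$.
\end{lemma}

\begin{proof}
Let $R^{(k)}$ be the process that sums the nominal sizes of the jumps of level greater than $k$. It has mean $v_kt$, and its jumps are at most $x_{k+1}$. We claim that on a time interval of length $(1+\eps_k)T_k$, the following events hold together with probability $1-O(2^{-k/2})$:
\begin{itemize}
\item[(i)] $R^{(k)}$ increases by at least $d_k$.
\item[(ii)] The nominal sizes of the jumps of level $k$ sum to at most $(1+2\eps_k)w_k$.
\item[(iii)] There is no jump of level less than $k$.
\item[(iv)] $Y$ increases by at most $d_{k+1}$.
\item[(v)] The excesses of the jumps of level at least $k$ sum to at most $d_{k+1}$.
\end{itemize}
In (i), the mean is $(1+\eps_k)d_k$ and the variance is at most $2d_kx_{k+1}\le2^{1-k}d_k^2$. In (ii), the mean is at most $(1+\eps_k)w_k$ and the variance is at most $2w_kx_k=2^{1-k}w_k^2$. Chebyshev's inequality deals with both. For (iii), use~\eqref{eq:scales}. Event (iv) fails with probability
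\[
O(T_kd_{k+1}^{-\alpha})\le2^{-(A-\alpha B)k^2+O(k)} .
\]
In (v), the mean is at most $2T_k\sum_{j\ge k}2^jd_{j+2}/T_j\le2^{k+2}d_{k+2}\ll2^{-k}d_{k+1}$, and Markov's inequality applies. This proves the claim.

Fix $x\in[0,3x_{k_0+1}]$ and set $\tau_{k_0}=0$, $y_{k_0}=0$. Suppose inductively that $\tau_{k-1}$ is a stopping time with
\[
x+X_{\tau_{k-1}}\in[y_{k-1},y_{k-1}+3x_k],\qquad y_{k-1}\in d_{k-1}\Z\subset d_k\Z .
\]
Choose $r\in[0,d_k)$ such that $x+X_{\tau_{k-1}}+r\in d_k\Z$. Let $\tau_k$ be the first time at which $R^{(k)}$ has increased by at least $r$ since time $\tau_{k-1}$. Let $q$ be the number of jumps of level $k$ in $(\tau_{k-1},\tau_k]$, and set
\[
y_k=x+X_{\tau_{k-1}}+r+qx_k\in d_k\Z .
\]

Suppose that (i)--(v) hold on the interval starting at $\tau_{k-1}$. Then $\tau_k-\tau_{k-1}\le2T_k$. The overshoot of $R^{(k)}$ is at most $x_{k+1}$, and so are the two increments in (iv) and (v). Hence $x+X_{\tau_k}\in[y_k,y_k+3x_{k+1}]$. Moreover,
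\[
0\le y_k-y_{k-1}\le3x_k+d_k+(1+2\eps_k)w_k\le(1+6\eps_k)m_kd_k .
\]

By the strong Markov property, all the steps succeed with probability at least $1-O(2^{-k_0/2})$. This exceeds $\frac12$ for $k_0$ large. In that event, $\tau_k\le1$ for all $k$, and $x+X_{\tau_k}$ converges to a point of $K$. So $x\in K-\overline{X[0,1]}$. Integrating over $x$ gives the result.
\end{proof}

\begin{lemma}
$S_K(t)\ll t$ for $t>0$.
\end{lemma}

\begin{proof}
For a subordinator with zero drift, and any $w>0$,
\[
\big|[0,w]-\overline{X[0,t]}\big|\le w+\sum_{s\le t}\min\{X_s-X_{s-},w\}.
\]
Let $n>k_0$ and take $w=14w_{n+1}=14v_nT_{n+1}$. The set $K$ is covered by at most $\prod_{k_0<k\le n}(1+7\eps_k)m_k\ll1/v_n$ intervals of length $w$. Hence
\[
S_K(t)\ll v_n^{-1}\Big(w+t\int\min\{y,w\}\,d\Pi(y)\Big).
\]
We bound the integral by separating the levels up to $n$, the levels beyond $n$, and $Y$:
\[
\int\min\{y,w\}\,d\Pi\le w\sum_{j\le n}c_j+2v_n+O(w^{1-\alpha})\ll v_n .
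\]
Here we used~\eqref{eq:scales} for the first term. For the last term, we used that $w^{1-\alpha}=2^{-(1-\alpha)Bn^2+O(n)}$ and $(1-\alpha)B>B-A$. Thus $S_K(t)\ll T_{n+1}+t$, and we let $n\to\infty$.
\end{proof}

\subsection{Unimodal L\'evy measures}

Let $X$ be as in Example~\ref{ex:unimodal}. Then $\Pi$ is a mixture of Lebesgue measures on intervals $[0,b]$ and $[-b,0]$. For each $b>0$,
\[
\int_0^b(1-\cos\xi y)\,dy=b\Big(1-\frac{\sin b\xi}{b\xi}\Big)\gg b\min\{1,b^2\xi^2\}\ge\int_0^b\min\{1,\xi^2y^2\}\,dy .
\]
Hence $\Re\psi(\xi)\gg Q(|\xi|)$, with $Q$ as in Section~\ref{sec:aper}. On the other hand, $\Re\psi(\eta)\le2Q(|\xi|)$ for $|\eta|\le|\xi|$. So (A) holds.

If $\sigma>0$ or $\Pi$ is infinite, then $X$ has transition densities and Theorem~\ref{thm:aper} applies. Otherwise, $X$ is a compound Poisson process plus a drift $v$. When $v\neq0$, a point is thin and not polar. When $v=0$, every point is regular for itself, so the only semipolar set is empty and (H) holds.

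\end{document}
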